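\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Definition}[equation]{Definition}

\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\ze}{\zeta}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vsp}{\vspace{2mm}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Density of homoclinic points beyond the $C^1$-topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Poincar\'e's conjecture on the generic density of homoclinic points in the
stable and unstable manifolds is proven in a topology finer than $C^1$: On
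closed manifolds of any dimension $d$, it holds for volume preserving and for
symplectic diffeomorphisms in the $C^{1+\al}$-topology with $\al=1/(25d^2)$.
The main step is a connecting lemma whose perturbation is supported near the
periodic point.
\end{abstract}

\maketitle

\section{Introduction}

A point which lies on both the stable and the unstable manifold of a hyperbolic
periodic point, and differs from it, is called homoclinic. For conservative
systems, such points are expected to be abundant. A conjecture going back to
Poincar\'e \cite{poincare} asserts that, for a $C^r$-generic volume preserving
or symplectic diffeomorphism of a closed manifold, the homoclinic points of every
hyperbolic periodic point are {\em dense} in its stable and in its unstable
manifold. We refer to Xia \cite{xia96}, \cite[\S 10]{xia06} for discussions of
the problem.

For $r=1$, the conjecture was proven by Takens \cite{takens} in 1972 and refined
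by Xia \cite{xia96}. Today it is part of an extensive $C^1$-theory built on
Pugh's closing lemma \cite{pugh}, \cite{pugh-robinson} and Hayashi's connecting
lemma \cite{hayashi}, see Bonatti $\&$ Crovisier \cite{bc} and Arnaud $\&$
Bonatti $\&$ Crovisier \cite{abc}.
For $r>1$, the generic {\em existence} of homoclinic points on surfaces was
obtained by Robinson \cite{robinson}, Pixton \cite{pixton}, Oliveira
\cite{oliveira} and Le Calvez $\&$ Sambarino \cite{lcs}. These proofs use that
a curve locally separates a surface. In dimension three and higher, we are not
aware of a proof of the conjecture in any topology finer than $C^1$.

\vsp

The difficulty is a mismatch of scales. A $C^{1+\al}$-small perturbation
supported in a ball of radius $R$ displaces points by at most $R^{1+\al}$. An
orbit which comes that close to the stable manifold has usually come $R$-close
many times before. The perturbation may disturb these earlier visits, and then
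the orbit is lost.

Our approach bears a resemblance to Hohloch's construction of a Floer homology for
homoclinic tangles \cite{hohloch}. There the accumulation of the invariant
manifolds is overcome by keeping only the {\em primary} homoclinic points, whose
connecting segments to the fixed point have no further contractible
intersection. They can be listed in one fundamental domain and followed through
local moves. We work with orbits instead of curves, in arbitrary
dimension. We consider only orbits in the unstable manifold whose visits to a box
around a point of the stable manifold are exhausted by a short list of mutually
separated ones, and we show that this property can be maintained while the box
shrinks. No Floer homology is needed.

\vsp

Throughout, $M$ is a closed manifold of dimension $d\geq 2$ and $\om$ is a smooth
volume form or a symplectic form. Diffeomorphisms preserving $\om$ are called
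{\em conservative}. For $0<\al<1$, let $\Diff^{1+\al}_\om(M)$ be the closure of
the smooth conservative diffeomorphisms in the space of
$C^{1+\al}$-diffeomorphisms. It is separable and completely metrizable.

\begin{Theorem}[Density]
\label{density}
Let $0<\al\leq 1/(25d^2)$. For every $f$ in a residual subset of
$\Diff^{1+\al}_\om(M)$ and every hyperbolic periodic point $p$ of $f$, the
transverse homoclinic points of $p$ are dense in $W^s(p)$ and in $W^u(p)$ with
respect to their intrinsic topologies. In the symplectic case, the same is true
within the closure of the smooth Hamiltonian diffeomorphisms.
\end{Theorem}

\begin{Corollary}
\label{strong}
For such $f$ and $p$, the closures of $W^s(p)$ and $W^u(p)$ in $M$ both equal the
homoclinic class of $p$. Given nonempty open sets $D^u\subset W^u(p)$ and
$D^s\subset W^s(p)$, some iterate of $D^u$ has a transverse intersection point
with $D^s$.
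\end{Corollary}

In particular, the invariant manifolds are strongly intersecting in the
terminology of \cite{hohloch}. Both statements follow from a perturbation result
without genericity assumptions. We call a diffeomorphism {\em admissible} if it
is smooth, conservative and, in the symplectic case, Hamiltonian.

\begin{Theorem}[Connecting]
\label{connecting}
Let $\al=1/(25d^2)$. Let $f$ be a smooth conservative diffeomorphism and $p$ a
hyperbolic periodic point with orbit $O$. Let $N\supset O$ be open, let
$z\in W^s(O)\setminus O$ have its forward orbit in $N$, and let $U$ be a
neighbourhood of $z$. Then there are admissible $h$, arbitrarily
$C^{1+\al}$-close to the identity, fixing $p$ and supported arbitrarily close to
$p$, with the following property: For $h\circ f$, the orbit $O$ is hyperbolic and
has a transverse homoclinic point in $U$ whose forward orbit stays in $N$.
\end{Theorem}

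The exponent does not depend on the eigenvalues of $p$, which is essential for
Theorem \ref{density}. We have not optimized it. The method is limited to small
$\al$ and does not decide the conjecture for $r\geq 2$.

\vsp

The proof uses boxes near $p$, called {\em gates}, which are so long compared
with their width $R$ that a ball of radius $R$ fills only a fraction $R^{1/2}$ of
them. On the other hand, the number of visits needed for a return of precision
$R^{1+\al}$ is only a small power of $1/R$. Since volume is preserved, the orbit
segments between consecutive visits can be drawn at random from sets of positive
measure. This separates all visits from each other, so that each one can be
perturbed individually. Gluing such loops, we lead an orbit from $W^u(O)$ through
a nested sequence of gates towards the orbit of $z$.

Several ingredients are classical. Recurrence near a saddle was used by Takens
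\cite{takens}. Distributing a jump over different times according to expansion is
due to Pugh \cite{pugh}, and joining many orbit segments in one box to Hayashi
\cite{hayashi}. Travelling along a path by concatenating recurrent segments goes
back to Oxtoby $\&$ Ulam \cite{oxtoby-ulam}.

\section{Moves, gates and passes}

Until the end of the proof of Theorem \ref{connecting}, we fix $\al=1/(25d^2)$.
We work in a Darboux resp.\ Moser chart centered at $p$, in which $\om$ has
constant coefficients. The period of $p$ is denoted by $\tau$.

\subsection{Moves and linearization}

This subsection provides the elementary perturbations.

\begin{Lemma}
\label{moves}
Let $r,\eta\leq 1$ and $a,a'\in B(w,r/2)$ with $|a-a'|\leq \eta r^{1+\al}$. Then
there is an admissible $h$, compactly supported in $B(w,r)$, with $h(a)=a'$ and
$\|h-\Id\|_{C^{1+\al}}\leq C\eta$. We call it a {\em move of size $\eta$}. A
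product of any finite number of moves of size $\eta$ in disjoint balls is
$2C\eta$-close to the identity.
\end{Lemma}

\begin{proof}
Set $v=a'-a$. Multiply a linear primitive of $\iota_v\om$ vanishing at $w$ by a
cutoff function of scale $r$. Its differential is $\iota_\xi\om$ for a vector
field $\xi$ which equals $v$ on $B(w,r/2)$ and satisfies
$\|D^i\xi\|\leq C|v|r^{-i}$ for $i\leq 2$. The time-one map $h$ sends $a$ to $a'$,
and $\|D^i(h-\Id)\|\leq C\eta r^{1+\al-i}$ for $i\leq 2$. Interpolation gives the
H\"older bound. For a product, $h-\Id$ is a sum of terms with disjoint supports,
and at most two of them contribute to a given H\"older quotient.
\end{proof}

\begin{Lemma}
\label{linear}
There are admissible $h_0$, arbitrarily $C^{1+\al}$-close to the identity and
supported arbitrarily close to $p$, such that $(h_0\circ f)^\tau$ coincides with
$A:=Df^\tau(p)$ near $p$.
\end{Lemma}

\begin{proof}
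The germ $\psi=A\circ f^{-\tau}$ is tangent to the identity. The conservative
germs $\psi_t(w)=\psi(tw)/t$ join $\Id$ to $\psi$ and are generated by vector
fields $\xi_t=O(|w|^2)$. The radial primitive of $\iota_{\xi_t}\om$ vanishes to
third order. Cutting it off at scale $r$, we obtain a time-one map $h_0$ which
equals $\psi$ near $0$ and satisfies $\|D^i(h_0-\Id)\|\leq Cr^{2-i}$ for
$i\leq 2$. Thus $\|h_0-\Id\|_{C^{1+\al}}\leq Cr^{1-\al}$.
\end{proof}

Local stable manifolds depend continuously on the diffeomorphism. Hence the
hypotheses of Theorem \ref{connecting} persist for $h_0\circ f$, with $z$ replaced
by a nearby point. From now on, we therefore assume $f^{\pm\tau}=A^{\pm1}$ on a
neighbourhood $V$ of $p=0$ with $f^i(V)\cap V=\emptyset$ for $0<i<\tau$. For $h$
supported in $V$, we then have $(h\circ f)^\tau=h\circ A$ on $V$.

Write points as $(x,y)\in E^u\oplus E^s$ and $A=A_u\oplus A_s$. Choose a Euclidean
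norm with $E^u\perp E^s$ and $\|A_u^{-1}\|,\|A_s\|\leq\lam<1$. Since volume is
preserved,
\[
\Lam:=|\det A_u|=|\det A_s|^{-1}>1 .
\]
All singular values of $A_u$ and $A_s^{-1}$ exceed $1$, and thus
$\|A_u\|,\|A_s^{-1}\|\leq\Lam$. We abbreviate $\bar\lam=(1+\lam)/2$ and
$c_0=(1-\lam)/4$.

\subsection{Gates}

The construction depends on an integer $m$ which is always assumed to be
sufficiently large. Positive constants $c$, $C$ may depend on $d$, $A$ and the
chart, but not on $m$ or on the level $k$ introduced below.

Fix an iterate $(0,y_1)\in V$ of $z$ on the local stable manifold of $p$. We have
$|A_s^my_1|\geq\Lam^{-m}|y_1|$, and each application of $A_s$ reduces the norm by
a factor of at most $\Lam$. Hence there are a further iterate $z_*=(0,y_*)$ of $z$
and a number $R\in[\Lam^{-2m},\Lam^{1-2m}]$ with $|A_s^my_*|=\bar\lam R$. For
$k\geq m$, we set
\begin{equation}
\label{parameters}
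R_k:=R\Lam^{2m-2k},\qquad \ka_k:=\Lam^{-k/(12d^2)},\qquad T_k:=\ka_k^{-10d}.
\end{equation}
The sequence $T_kR_k$ decreases, and our choice of $\al$ yields
\begin{equation}
\label{cost}
\ka_kR_k^{-\al}\leq\ka_k^{1/25}\leq\ka_m^{1/25}.
\end{equation}

The {\em gate of level $k$} is $Q_k:=\chi_k(\Om_k)$, where
\begin{align*}
\Om_m&:=\{|X|<1,\ |Y|<1<|A_s^{-1}Y|\}, & \chi_m(X,Y)&:=(RX,\,RA_s^{-m}Y),\\
\Om_k&:=\{|X|<1,\ |Y|<c_0\}, & \chi_k(X,Y)&:=(R_kX,\,y_*+R_kA_s^{-k}Y)
\end{align*}
for $k>m$. Thus the first gate is a thickened fundamental domain of the stable
manifold, and the later ones are centered at $z_*$. The set $\Om_m$ contains
$\{|X|<1,\ \lam<|Y|<1\}$, and $\ze_*:=\chi_m^{-1}(z_*)=(0,Y_*)$ satisfies
$|Y_*|=\bar\lam$. The linear part of $\chi_k^{-1}\chi_{k+1}$ is
$\Lam^{-2}(\Id\oplus A_s^{-1})$. It follows that $Q_{k+1}\subset Q_k$, that the
gates shrink to $z_*$, and that $\chi_{k+1}^{-1}\chi_k$ is $\Lam^2$-Lipschitz.

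The {\em floors}
\[
S_i:=\{(x,y)\in V\mid |A_s^{m-i}y|<R<|A_s^{m-i-1}y|\},\qquad i\geq0,
\]
are pairwise disjoint and miss $\{y=0\}$. On $S_0,\dots,S_m$, we have
$|y|>R/\Lam$. For $0\leq i\leq k$, the set $A^iQ_k$ lies within distance
$C\Lam^{-m}$ of $p$ and is contained in $S_i$.

The {\em depth} of $\ze\in\Om_k$ is its distance to $\partial\Om_k$. The linear
parts of $\chi_k$ and $A^k\chi_k$ are $R_k(\Id\oplus A_s^{-k})$ and
$R_k(A_u^k\oplus\Id)$. So, if $\ze$ has depth at least $\theta$, then
\begin{equation}
\label{depth}
B(\chi_k\ze,\theta R_k)\subset Q_k,\qquad
B(A^k\chi_k\ze,\theta R_k)\subset A^kQ_k .
\end{equation}
Let $\mu$ denote the normalized volume on $\Om_k$ and on $Q_k$. Computing
determinants, we get for all $x_0$, $y_0$ and $T\geq1$
\begin{equation}
\label{room}
\mu\{|A_u^k(x-x_0)|<TR_k\}+\mu\{|y-y_0|<TR_k\}
\leq CT^d\Lam^{-k}=CT^d\ka_k^{12d^2}.
\end{equation}

\subsection{Passes}

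A jump inside a gate is carried out in two steps. The $x$-coordinate is changed
on arrival, and the $y$-coordinate after the difference has been contracted.

\begin{Definition}
\label{pass}
Let $C_0=16d\Lam^3/c_0^2$. A {\em pass of level $k$} consists of a number
$\theta\in\,]0,1]$ and points $\ze,\ze'\in\Om_k$ of depth at least $\theta$ with
$|\ze-\ze'|\leq C_0\ka_k\theta^{1+\al}$. We call $e=(x,y)=\chi_k\ze$ its
{\em entry}, $e'=(x',y')=\chi_k\ze'$ its {\em exit} and $(x',y)$ its
{\em midpoint}. Its {\em entry ball} and {\em exit ball} are the balls of radius
$\theta R_k/10$ around $e$ and $A^ke'$.
\end{Definition}

By \eqref{depth}, these balls lie in $Q_k\subset S_0$ and in $A^kQ_k\subset S_k$.
We attach to the pass a move in each of them, sending
\[
e\mapsto(x',y)\qquad\mbox{resp.}\qquad A^k(x',y)\mapsto A^ke' .
\]
Both displacements are at most $R_k|\ze-\ze'|$. By \eqref{cost}, the moves have
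size $C\ka_m^{1/25}$.

\section{Loops in general position}

This section contains the two measure theoretic tools. The first one produces a
loop of a return map, with very small jumps, whose visits avoid a given small set
and a given small relation.

\begin{Lemma}[Loops]
\label{loops}
Let $\Om$ be one of the two domains $\Om_m$, $\Om_{m+1}$ and fix $c,C>0$. The
following holds for sufficiently small $\ka$. Let $F:\Om\to\Om$ be defined almost
everywhere and preserve $\mu$. Let $E,Z\subset\Om$ and
$\Delta\subset\Om\times\Om$ be measurable with
\[
\mu(E)\geq c\ka^d,\qquad \mu(Z)\leq C\ka^{2d+2},\qquad
(\mu\times\mu)(\Delta)\leq C\ka^{7d^2}.
\]
Then there are $1\leq n\leq\ka^{-d-1}$ and points $\ze_i,\ze_i'\in\Om\setminus Z$
for $0\leq i\leq n$ such that
\begin{enumerate}[(1)]
\item $\ze_0',\ze_n'\in E$ and $\ze_{i+1}=F(\ze_i')$ for $i<n$,
\item $\ze_i$ and $\ze_i'$ have depth at least $\ka^{2d+2}$ and
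$|\ze_i-\ze_i'|\leq\sqrt d\,\ka^{2d+4}$,
\item $(\ze_i,\ze_j)\notin\Delta$ and $(\ze_i',\ze_j')\notin\Delta$ for $i<j$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Set $\theta=\ka^{2d+2}$ and take a cubical grid of side $\ka^{2d+4}$. The cubes
consisting of points of depth at least $\theta$ are called inner cells. The rest
of $\Om$ forms a single outer cell, whose measure is comparable to $\theta$.
Enlarging $C$ as necessary, every cell has measure at least $1/D$ with
$D=C\ka^{-2d^2-4d}$.

Define a Markov chain as follows. Draw $\ze_0$ according to $\mu$. Given $\ze_i$,
draw $\ze_i'$ uniformly from the cell of $\ze_i$ and set $\ze_{i+1}=F(\ze_i')$.
Both steps preserve $\mu$, so all $\ze_i$ and $\ze_i'$ have law $\mu$.

Conditioned on $\ze_i$, the law of $\ze_i'$ is at most $D\mu$. All subsequent
steps preserve this inequality. Therefore the law of $(\ze_i,\ze_j)$ is at most
$D\,\mu\times\mu$ for $i<j$. The same is true for $(\ze_i',\ze_j')$, since the law
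of $\ze_j'$ conditioned on the whole past is at most $D\mu$.

Let $J=\lfloor\ka^{-d-1}\rfloor$. Call an outcome bad if, within the indices
$0,\dots,J$, some point lies in $Z$ or in the outer cell, or some pair violates
(3). This has probability at most
\[
CJ\ka^{2d+2}+CJ^2D\ka^{7d^2}\leq C\ka^{d+1}+C\ka^{5d^2-6d-2}\leq C\ka^{d+1}.
\]
Let $\nu$ be the number of $i\leq J$ with $\ze_i'\in E$, and set $\nu=0$ for bad
outcomes. The expectation of $\nu$ is at least $(J+1)(c\ka^d-C\ka^{d+1})>1$. Hence
some outcome which is not bad has two such indices. The part of the sequence
between them is the required loop.
\end{proof}

Since $(2d+2)\al\leq1$, item (2) with $\ka=\ka_k$ says that $(\ze_i,\ze_i')$ is a
pass of level $k$ with $\theta=\ka_k^{2d+2}$.

\vsp

The second tool shows that an obstacle far from the center occupies a small part
of {\em every} gate with that center. It is a consequence of Anderson's inequality
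\cite{anderson}, whose short proof we include.

\begin{Lemma}
\label{convex}
Let $K$ and $G$ be bounded open convex sets which are symmetric about the origin,
and let $v\notin TG$ with $T\geq2$. Then $\vol(K\cap(v+G))\leq\frac2T\vol(K)$.
\end{Lemma}

\begin{proof}
Set $K_t=K\cap(tv+G)$. For $0\leq t\leq1$, we have
$K_t\supset\frac{1+t}2K_1+\frac{1-t}2(-K_1)$. The Brunn--Minkowski inequality
gives $\vol(K_t)\geq\vol(K_1)$. The sets $K_t$ with $t\in\frac2T\Z\cap[0,1]$ are
pairwise disjoint, and there are more than $T/2$ of them.
\end{proof}

\section{Primary configurations}

\subsection{Definition}

Now we describe the class of partially constructed orbits with which we work.
Suppose we are given $x_\circ\in E^u$ and a finite list of passes with levels
$j_a\leq k$ and midpoints $(x_a,y_a)$. With respect to these data, we call
$x\in E^u$ {\em clear at level $k$} if
\begin{equation}
\label{clearx}
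\begin{gathered}
|A_u^kx|\geq T_kR_k,\qquad
|A_u^{j_a}(x-x_a)|\geq R_{j_a}\ \mbox{ for all }a,\\
|A_u^ix-x_\circ|\geq R\ \mbox{ for }m<i\leq k,
\end{gathered}
\end{equation}
and we call $y\in E^s$ {\em clear at level $k$} if
\begin{equation}
\label{cleary}
|y-y_*|\geq T_kR_k,\qquad |y-y_a|\geq R_{j_a}\ \mbox{ for all }a .
\end{equation}

A {\em configuration of level $k$} consists of
\begin{enumerate}[(1)]
\item a point $x_\circ$ with $T_mR\leq|x_\circ|\leq\Lam^mR$, together with a move
of size $C\ka_m^{1/25}$ in the ball $B_\circ$ of radius
$r_\circ=(1-\lam)R/(10\Lam)$ around $(x_\circ,0)$,
\item a finite list of passes with nondecreasing levels in $[m,k]$, such that both
coordinates of each midpoint are clear, at the level of its pass, with respect to
the preceding passes.
\end{enumerate}

All balls of a configuration are disjoint. Indeed, two entry balls are separated
by \eqref{cleary}, and two exit balls of the same level by \eqref{clearx}. The
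remaining pairs of entry and exit balls lie in different floors. The ball
$B_\circ$ misses $S_0,\dots,S_m$, and it misses the exit balls of higher level by
\eqref{clearx}. Let $h$ be the product of all moves and $g=h\circ f$. Then $h$ is
the identity near $O$, and Lemma \ref{moves} gives
\begin{equation}
\label{small}
\|h-\Id\|_{C^{1+\al}}\leq C\ka_m^{1/25},
\end{equation}
regardless of $k$ and of the number of passes.

\begin{Definition}
\label{primary}
A configuration of level $k$ is {\em primary with tip $e$} if
\begin{enumerate}[(1)]
\item $e\in Q_k\cap W^u(O,g)$ and the $y$-coordinate of $e$ is clear at level $k$,
\item every point $g^{-i}(e)$, $i\geq1$, which lies in $Q_k$ is the midpoint of a
listed pass.
\end{enumerate}
\end{Definition}

If the tip lies in $Q_{k+1}$, then the configuration is also primary of level
$k+1$.

\begin{Lemma}
\label{obstacles}
Fix $C_1$ and consider a configuration of level $k$ with at most
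$C_1\ka_k^{-d-2}$ passes. The set of $(x,y)\in Q_k$ for which $x$ or $y$ is not
clear at level $k$ has $\mu$-measure at most $C\ka_k^{2d+2}$, where $C$ may depend
on $C_1$.
\end{Lemma}

\begin{proof}
Write $\ka=\ka_k$. By \eqref{room}, the first conditions in \eqref{clearx} and
\eqref{cleary} exclude measure at most $C\ka^{2d^2}\leq C\ka^{2d+2}$. If $k=m$,
each pass excludes at most $C\ka^{12d^2}$, the condition involving $x_\circ$ is
empty, and we are done.

Let $k>m$. On $Q_k$, we have $|A_u^ix|\leq\Lam^kR_k$ for $0\leq i\leq k$ and
$|y-y_*|\leq\Lam^kR_k$. Consider a pass of level $j$. Its midpoint satisfies
$|A_u^jx_a|\geq T_jR_j$ and $|y_a-y_*|\geq T_jR_j$.

{\em Case $j\leq k/2$}: Then $\Lam^kR_k\leq R_j$. Since $T_j\geq2$, the pass
excludes no point of $Q_k$.

{\em Case $j>k/2$}: The gate is the product of two convex sets which are symmetric
about $0$ and $y_*$. We apply Lemma \ref{convex} to the factors with
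$G=\{|A_u^jx|<R_j\}$ resp.\ $G=\{|y|<R_j\}$. The pass excludes measure at most
$4/T_j\leq4T_k^{-1/2}=4\ka^{5d}$.

Thus all passes together exclude at most $4C_1\ka^{4d-2}\leq4C_1\ka^{2d+2}$. The
conditions involving $x_\circ$ are treated in the same way, using
$|x_\circ|\geq T_mR$. For $m\leq k/2$, they exclude nothing. For $m>k/2$, each of
them excludes at most $2/T_m\leq2\ka^{5d}$, and their number is at most
$k\leq C/\ka$.
\end{proof}

\subsection{Gluing}

The next statement attaches a loop to the tip. The moves made so far are treated
as part of the dynamics. This matters since the new loop may cross the larger
gates far too often to avoid the old balls.

\begin{Proposition}[Gluing]
\label{gluing}
Fix $C_1$ and let $m$ be large. Consider a primary configuration of level $k$ with
at most $C_1\ka_k^{-d-2}$ passes and tip $e=\chi_k\ze$. Let $\xi\in\Om_k$ have
depth at least $c_0$ and satisfy $|\xi-\ze|\leq3\Lam^3\ka_k$. Then we can append at
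most $\ka_k^{-d-1}$ passes of level $k$ and obtain a primary configuration whose
tip lies in $\chi_k(B(\xi,2\ka_k))$.
\end{Proposition}

\begin{proof}
Let $g$ be the diffeomorphism of the given configuration, and let $F$ be its first
return map to $Q_k$, read in $\Om_k$. By Poincar\'e recurrence, $F$ is defined
almost everywhere and preserves $\mu$. Let $Z$ consist of the set in Lemma
\ref{obstacles} and of the points whose $y$-coordinate is within $R_k$ of that of
$e$. Let $\Delta$ be the set of pairs $(x,y)$, $(\tilde x,\tilde y)$ with
\begin{equation}
\label{collision}
|A_u^k(x-\tilde x)|<R_k\qquad\mbox{or}\qquad|y-\tilde y|<R_k .
\end{equation}
We read both sets in $\Om_k$. By \eqref{room} and Lemma \ref{obstacles}, we can
apply Lemma \ref{loops} with $E=B(\xi,\ka_k)$.

Set $e_0=e$ and $e_i=\chi_k\ze_i$ for $1\leq i\leq n$, and $e_i'=\chi_k\ze_i'$. We
append the passes with entry $e_i$ and exit $e_i'$ for $0\leq i<n$. For $i=0$,
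this is a pass with $\theta=c_0/2$, because $|\ze-\ze_0'|\leq4\Lam^3\ka_k$. By the
choice of $Z$ and $\Delta$, we obtain a configuration, and the $y$-coordinate of
$e_n$ is clear with respect to it. Moreover $|\ze_n-\xi|<2\ka_k$. Let $h'$ be the
product of the new moves, so that $\tilde g=h'\circ g$ is the new diffeomorphism.
We determine the backward $\tilde g$-orbit of $e_n$ in three steps.

\vsp

{\em Step 1: Let $x'$ be the $x$-coordinate of a new midpoint, and let
$w=(x,y)\in Q_k$ satisfy $|A_u^k(x-x')|\leq R_k/10$. Then $g^{i\tau}(w)=A^iw$ for
$0\leq i\leq k$.}

We have to show that $A^iw\in S_i$ lies in no old ball for $1\leq i\leq k$. The
only candidates are $B_\circ$, if $i>m$, and the exit balls of level $i$. Since
$|A_u^i(x-x')|\leq R_k/10$ and $x'$ is clear, we have $|A_u^ix-x_\circ|\geq9R/10$
resp.\ $|A_u^i(x-x_a)|\geq9R_i/10$. This excludes both.

In particular, every point of a new exit ball is of the form $g^{k\tau}(w)$ with
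$w$ as above.

\vsp

{\em Step 2: The points $g^{-i}(e)$, $i\geq1$, lie in no new ball.}

Such a point in a new entry ball would be an old midpoint by Definition
\ref{primary}, contradicting \eqref{cleary}. Suppose it lies in a new exit ball.
Then the corresponding $w\in Q_k$ from Step 1 also belongs to the backward orbit of
$e$, and is therefore an old midpoint $(x_a,y_a)$. But then
$|A_u^{j_a}(x_a-x')|\leq R_k/10<R_{j_a}$, contradicting \eqref{clearx}.

Hence $g^{-1}(e)$ has the same backward orbit under $\tilde g$ as under $g$, and
$\tilde g$ maps it to the first new midpoint.

\vsp

{\em Step 3: The orbit follows the loop.}

Start at the midpoint of the $i$th new pass. By Step 1, its orbit runs linearly
through $S_1,\dots,S_{k-1}$, where there are no new balls. In $S_k$, it is moved to
$A^ke_i'$, which equals $g^{k\tau}(e_i')$, again by Step 1. Let $t_i>k\tau$ be the
first return time of $e_i'$ to $Q_k$ under $g$. For $k\tau<t<t_i$, the point
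$g^t(e_i')$ is not in $Q_k$. It is not in a new exit ball either, since otherwise
$g^{t-k\tau}(e_i')\in Q_k$. Thus the orbit arrives undisturbed at $e_{i+1}$. If
$i+1<n$, it is moved to the next midpoint. The point $e_n$ lies in no ball.

\vsp

So $e_n\in W^u(O,\tilde g)$, and all its earlier visits to $Q_k$ are listed
midpoints.
\end{proof}

\subsection{Leaving the unstable manifold}

It remains to find a first primary configuration. Let $\Gamma$ be the connected
component of
\[
\{(X,Y)\mid |X|\leq\tfrac12,\ \bar\lam-c_0\leq|Y|\leq\bar\lam+c_0\}\subset\Om_m
\]
which contains $\ze_*$. This set has two components if $\dim E^s=1$ and is
connected otherwise. All its points have depth at least $c_0$.

\begin{Proposition}
\label{start}
For large $m$, there is a primary configuration of level $m$ with at most
$\ka_m^{-d-1}$ passes whose tip is $\chi_m\ze$ with $\ze$ at distance at most
$\ka_m$ from $\Gamma$.
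\end{Proposition}

\begin{proof}
Write $\ka=\ka_m$, and let $t\geq1$ be minimal with $\ka\|A_s^{-t}\|\geq2$. We
consider
\[
E:=\{(X,Y)\in\Gamma\mid |A_u^tX|<\tfrac12,\ |A_s^tY|<\ka\}.
\]
The ellipsoid $\{|A_s^tY|<\ka\}$ is the image of the unit ball under
$\ka A_s^{-t}$, whose norm lies in $[2,2\Lam]$. Its longest axis contains a point
$Y_0$ with $|Y_0|=\bar\lam$ and $(0,Y_0)\in\Gamma$. The preimage of $Y_0$ has norm
at most $1/2$, and the ball of radius $c_0/(2\Lam)$ around it is mapped into
$B(Y_0,c_0)$. So $B(Y_0,c_0)$ contains a definite fraction of the ellipsoid. Since
$|\det A|=1$, we conclude $\mu(E)\geq c\ka^d$.

For $\ze=(X,Y)\in E$, the linear orbit of $\chi_m\ze$ stays within $C\Lam^{-m}$ of
$p$ for $m+t$ steps. It ends at
\[
b(\ze):=f^{(m+t)\tau}(\chi_m\ze)=(RA_u^{m+t}X,\,RA_s^tY),
\]
which is $\ka R$-close to the local unstable manifold $\{y=0\}$.

Let $F$ be the first return map of $f$ to $Q_m$. By the {\em excursion} of a point
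of $Q_m$, we mean its forward $f$-orbit before the first return. The sets
$f^i(\{\mbox{return time}>i\})$, $i\geq0$, are pairwise disjoint. Hence the points
whose excursion meets a given set $B$ have volume at most $\vol(B)$. For a ball of
radius $R$, this is a fraction of at most $C\Lam^{-m}=C\ka^{12d^2}$ of $Q_m$.

Let $\Delta$ consist of the pairs \eqref{collision} with $k=m$, and of the pairs
$(\ze,\tilde\ze)$ such that $\ze\in E$ and the excursion of $\chi_m\tilde\ze$ meets
$B(b(\ze),R)$. Let $Z$ consist of the points which violate the first condition in
\eqref{clearx} or \eqref{cleary}, and of the null set of points whose $f$-orbit
meets $\partial Q_m$. By \eqref{room}, Lemma \ref{loops} applies. Set
$e_i=\chi_m\ze_i$ and $e_i'=\chi_m\ze_i'$ and write
$b:=b(\ze_0')=(x_\circ,y_\circ)$. We have
\[
|x_\circ|\geq T_mR,\qquad|A_u^{-m}x_\circ|<R/2,\qquad|y_\circ|<\ka R .
\]
We take the move in $B_\circ$ which sends $(x_\circ,0)$ to $b$, and the passes
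$(\ze_i,\ze_i')$ for $0<i<n$. This is a configuration of level $m$, and the
$y$-coordinate of $e_n$ is clear. We claim that it is primary with tip $e_n$.

The points $(A_u^{-i}x_\circ,0)$, $i\geq1$, lie in no floor and have distance at
least $(1-\lam)|x_\circ|>r_\circ$ from $(x_\circ,0)$. Therefore $b\in W^u(O,g)$,
and its backward orbit misses $Q_m$.

Next we show that the excursion of $e_0'$ does not meet $B_\circ$ after $b$. Let
$w=(x,y)\in B_\circ$ lie on this excursion. Then $y\neq0$, since the backward orbit
of $w$ meets $Q_m$. Choose $i\geq0$ with $|A_s^{-i}y|<R\leq|A_s^{-i-1}y|$. As
$|A_u^{-m}x|<R/2+r_\circ<R$, the point $A^{-m-i}w$ lies in the closure of $Q_m$.
The linear orbit from there to $w$ stays in $V$ and is thus part of the $f$-orbit
of $w$. By the choice of $Z$, we get $A^{-m-i}w\in Q_m$. The floors being disjoint,
this is the last visit to $Q_m$ before $w$, so it equals $e_0'$. Hence
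$w=A^{i-t}b$. For $i>t$, we would have $|x|\geq|x_\circ|/\lam$, which is impossible
in $B_\circ$.

The excursions of $e_1',\dots,e_{n-1}'$ miss $B_\circ\subset B(b,R)$ by the choice
of $\Delta$. The linear segments issuing from the midpoints miss it since they lie
in $S_0,\dots,S_m$. Finally, an excursion meets $Q_m$ only at time $0$ and $A^mQ_m$
only at time $m\tau$. So the $g$-orbit of $b$ runs through the listed passes to
$e_n$ without any other visit to $Q_m$.
\end{proof}

\section{Homoclinic points}

\subsection{The proof of Theorem \ref{connecting}}

We first lead the tip across the first gate to $z_*$ and then descend through the
levels.

Start with the configuration of Proposition \ref{start}. Any two points of
$\Gamma$ are joined within $\Gamma$ by a path of bounded length. Hence there are at
most $C/\ka_m$ points in $\Gamma$, with consecutive distances at most $\ka_m$, of
which the first is $\ka_m$-close to the tip, read in $\Om_m$, and the last is
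$\ze_*$. We apply Proposition \ref{gluing} to these points one after the other.
Afterwards, the tip lies in $\chi_m(B(\ze_*,2\ka_m))$.

Assume inductively that, in the coordinates of level $k$, the tip is
$2\ka_k$-close to $z_*$. In the coordinates of level $k+1$, it then has norm at
most $2\Lam^2\ka_k\leq3\Lam^3\ka_{k+1}$. In particular, it lies in $Q_{k+1}$, and
the configuration is primary of level $k+1$. One application of Proposition
\ref{gluing} with $\xi=0$ completes the induction step. Up to level $k$, the number
of passes is at most
\[
C\ka_m^{-d-2}+\sum_{j=m+1}^k\ka_j^{-d-1}\leq C_1\ka_k^{-d-2}.
\]
Here $C_1$ depends only on $d$, $\Lam$ and the bound for the length of paths in
$\Gamma$. So it can be fixed before $m$, and all applications of Proposition
\ref{gluing} are justified.

\vsp

Stop at some level $k>m$ with tip $e=(x,y)$, so that $|x|\leq2\ka_kR_k$. We add a
last move of size $C\ka_m^{1/25}$ in $B(e,c_0R_k/20)\subset Q_k$ which sends $e$ to
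$(0,y)$. By Definition \ref{primary}, this ball misses the other balls and the
strict backward orbit of $e$. Denote the resulting maps again by $h$ and $g$. Then
\eqref{small} still holds, $(0,y)\in W^u(O,g)$ and $g^{-1}(0,y)=f^{-1}(e)$. For
$i\geq1$, the point $A^i(0,y)$ lies in $S_i\cap\{x=0\}$. It misses the exit balls
by the first condition in \eqref{clearx}, and it misses $B_\circ$ since
$|x_\circ|\geq T_mR$. Therefore $(0,y)$ is homoclinic to $O$.

Now we locate this orbit. For every $k$, all balls lie in the compact set
\[
K_m:=\{|x|\leq2\Lam^mR,\ |A_s^my|\leq R\},
\]
which shrinks to $p$ for $m\to\infty$. Write $z_*=f^l(z)$. For large $m$, the
points $f^i(z)$ with $0\leq i<l$ are not in $K_m$. This is obvious for the finitely
many iterates up to $(0,y_1)$, and for the later ones it follows from
$|A_s^{m-1}y_*|\geq\bar\lam R/\lam>R$. Keep $m$ fixed and let $k\to\infty$. Then
$e\to z_*$. For large $k$, the points $f^{-1}(e),\dots,f^{-l}(e)$ thus lie in
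$N\setminus K_m$ and belong to the homoclinic $g$-orbit, and $f^{-l}(e)\in U$. For
large $m$, the forward orbit of $(0,y)$ stays in $N$ as well. By \eqref{small}, the
perturbation tends to the identity for $m\to\infty$.

\vsp

It remains to obtain transversality. The point $w=(0,y)$ is isolated in the closure
of its orbit. There are linear maps preserving $\om$, arbitrarily close to the
identity, which send $T_wW^u(O,g)$ to a complement of $T_wW^s(O,g)$. In the
symplectic case, this holds because both spaces are Lagrangian. We realize such a
map as derivative at $w$ of a $C^\infty$-small admissible diffeomorphism which
fixes $w$ and whose support contains no other point of the orbit closure. Composing
it with $g$ finishes the proof. \qed

\subsection{The proofs of Theorem \ref{density} and Corollary \ref{strong}}

We use the continuous dependence of local invariant manifolds on the diffeomorphism
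and Palis' $\lam$-lemma \cite{palis}. The latter states that the forward iterates
under $f^\tau$ of a disk of dimension $\dim W^u(p)$ which meets $W^s(p)$
transversely contain disks converging in $C^1$ to any given compact disk in
$W^u(p)$.

\begin{proof}[Proof of Theorem \ref{density}]
Let $p_0$ be a hyperbolic periodic point of $f_0\in\Diff^{1+\al}_\om(M)$. There are
open neighbourhoods $\mathcal U$ of $f_0$ and $N$ of the orbit of $p_0$ with the
following property. For $f\in\mathcal U$, the orbit has a hyperbolic continuation
$O_f\subset N$, and the set $W_f$ of points with forward orbit in $N$ is an open
neighbourhood of $O_f$ in its embedded local stable manifold. By separability,
countably many such pairs $(\mathcal U,N)$ account for all hyperbolic periodic
orbits of all diffeomorphisms.

Let $U$ belong to a countable basis of $M$. The set $\mathcal A$ of
$f\in\mathcal U$ with $W_f\cap U\neq\emptyset$ is open. So is the subset
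$\mathcal B$ on which $W_f\cap U$ contains a transverse homoclinic point of $O_f$.
Smooth diffeomorphisms are dense, and Theorem \ref{connecting} holds a fortiori for
smaller $\al$. Hence $\mathcal B$ is dense in $\mathcal A$, and
$\mathcal A\setminus\mathcal B$ is nowhere dense. Outside the union of these
countably many sets, the transverse homoclinic points of each hyperbolic periodic
orbit $O$ are dense in a neighbourhood of $O$ in $W^s(O)$, and by invariance in all
of $W^s(O)$. Applying Theorem \ref{connecting} to $f^{-1}$, we obtain the same for
$W^u(O)$.

Finally, we pass from $O$ to a point $p\in O$. By the $\lam$-lemma, the set of
$j\in\Z/\tau\Z$ for which $W^u(p)$ has a transverse intersection point with
$W^s(f^j(p))$ is closed under addition. Thus it is a subgroup. Let $q$ be a
transverse intersection point of $W^u(f^j(p))$ and $W^s(p)$. Then $-j$, and hence
$j$, lies in this subgroup. So $W^u(p)$ accumulates in $C^1$ on a disk around $q$ in
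$W^u(f^j(p))$. Therefore $q$ is a limit within $W^s(p)$ of transverse homoclinic
points of $p$. The argument for $W^u(p)$ is symmetric.

In the symplectic case, all perturbations are Hamiltonian, so the proof also
applies within the closure of the Hamiltonian diffeomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}]
By the homoclinic class of $p$, we mean the closure of the set of its transverse
homoclinic points, so the first claim is immediate. The set $D^u$ contains such a
point, and some compact disk in $W^u(p)$ crosses $D^s$ transversely. By the
$\lam$-lemma, so does a high iterate of $D^u$.
\end{proof}

\end{document}
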